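# Global exact controllability of semilinear waves in the geometric control time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the defocusing wave equation $\Box u+|u|^{p-1}u=g$, with $g$ supported in an open set $\omega$, can be steered between any two finite-energy states in any time $T$ for which $(\omega,T)$ satisfies the geometric control condition. The control time is therefore that of the linear equation, whatever the size of the data. This settles the uniform-time controllability problem for all energy-subcritical powers in dimensions at most three, and for the quintic equation in bounded domains of $\mathbb R^3$. The proof uses the self-interaction of large high-frequency waves to create forces outside $\omega$.

## 1. Introduction

### The problem

Let $M$ be a smooth compact connected Riemannian manifold of dimension $d\ge1$, with possibly empty boundary. We make the usual assumption that geodesics have no contact of infinite order with $\partial M$. The unit-speed generalized geodesic flow is then well defined and continuous [MS]. For an open set $\omega\subset M$, consider

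$$\Box u+f(u)=g,\qquad u|_{\partial M}=0,\qquad g=0\text{ for }x\notin\omega, \tag{1}$$

where $\Box=\partial_t^2-\Delta$ and $u$ is real. The state is $\mathbf u=(u,\partial_tu)\in\mathcal H=H^1_0\times L^2$.

The pair $(\omega,T)$ satisfies the *geometric control condition* (GCC) if every generalized geodesic $[0,T]\to M$ meets $\omega$. When $f=0$, GCC implies that any two states can be joined in time $T$ [BLR].

For $f(u)=u^3$, it has been an open problem whether any single time $T$ works for all pairs of states, even when $d=1$. See [ZZ, Co, JL2] for background. Coron, Krieger and Xiang [CKX] list uniform-time global controllability of semilinear wave equations among the longstanding open problems of nonlinear control.

### Previous results

The best results known to me are the following.

* **Fixed time, nearly linear $f$.** Zuazua [Zu] proved global controllability for $d=1$ and $f(s)=o(|s|\log^2|s|)$. He also showed that blow-up can prevent it for faster focusing growth. In higher dimensions, the results allow smaller powers of the logarithm and use geometric conditions stronger than GCC [FYZ, CLM].
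* **Power growth, time depending on the data.** Dehman, Lebeau and Zuazua [DLZ] proved this for defocusing subcritical $f$. Joly and Laurent [JL1, JL2] obtained it under GCC for analytic $f$.
* **Power growth, fixed time, restricted data.** Dehman and Lebeau [DL] require the low frequencies of the data to be small. So does Laurent [La] in the quintic case, under a stronger geometric condition. Perrin [Pe] treats data near a smooth, time-analytic trajectory.

The recent small-time approximate controllability theorem of Buffe, Duca and Parada [BDP] uses controls acting on all of $M$.

### New results

Throughout, we assume that $f\in C^1(\mathbb R)$ and

$$\lim_{|s|\to\infty}\frac{f'(s)}{|s|^{p-1}}=p\alpha\neq0,\qquad p>1, \tag{2}$$

with $p\le5$ if $d=3$, and $p<d/(d-2)$ if $d\ge4$. The case $(d,p)=(3,5)$ is called *critical*. All other cases are called *subcritical*.

Let $\sigma=1$ if $d=3$ and $p\ge4$, and let $\sigma=2$ otherwise. On a time interval of length $T$, put

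$$Y=L^\sigma_tL^2_x,\qquad \mathcal E=\{u\in C_tH^1_0\cap C^1_tL^2:\ \Box u\in Y\}.$$

Let $Y_\omega\subset Y$ consist of the functions vanishing for $x\notin\omega$. A *trajectory* is a function $u\in\mathcal E$ with $\Box u+f(u)\in Y_\omega$. This is the usual uniqueness class for (1).

**Theorem 1.** *Suppose that $(\omega,T)$ satisfies GCC. For any trajectories $u_-,u_+$ on $[0,T]$, there is a trajectory $u$ with $\mathbf u(0)=\mathbf u_-(0)$ and $\mathbf u(T)=\mathbf u_+(T)$.*

Theorem 1 holds for either sign of $\alpha$. Thus, under GCC, blow-up is the only obstruction to controllability.

**Corollary 2.** *Suppose that $(\omega,T)$ satisfies GCC and that either*

* *$\alpha>0$ and $p$ is subcritical, or*
* *$f(u)=u^5$ and $M$ is a bounded domain in $\mathbb R^3$.*

*Then any two states in $\mathcal H$ are joined in time $T$ by a solution of (1).*

Indeed, the uncontrolled equation is then globally well posed in both time directions, so we may take $u_\pm$ uncontrolled. This is classical in the subcritical case, and is the main theorem of [BLP] in the quintic case.

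The time is sharp, in the following sense.

**Proposition 3.** *Suppose that $p$ is subcritical and some generalized geodesic $[0,T]\to M$ misses $\overline\omega$. Then the states reachable in time $T$ from any given state form a meagre subset of $\mathcal H$.*

For example, $u_{tt}-u_{xx}+u^3=g$ on $(0,L)$, with $\omega=(a,b)$, is globally exactly controllable if $T>2\max(a,L-b)$. It is not if $T<2\max(a,L-b)$.

The proof gives no estimate of the cost of the control. It also uses the power asymptotics (2), so it does not cover every defocusing nonlinearity allowed in [DLZ].

### The idea

Sá Barreto and Stefanov [SS] probe a nonlinear medium with large high-frequency waves. These follow the linear rays, while their self-interaction accumulates along the rays and records an X-ray transform.

We use the dual mechanism. A large wave is launched from $\omega$ and absorbed when it returns to $\omega$. If it contains a first and a second harmonic, its self-interaction has nonzero mean. This mean acts on the rest of the solution as a force, given by the adjoint of a weighted ray transform. Such forces drive a second generation of waves, whose interactions produce arbitrary forces near one time slice. With these we can switch from $u_-$ to $u_+$.

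Several other ideas are borrowed. Iteratively enlarging the space of forces is the saturation principle of Agrachev and Sarychev [AS], and the use of large excursions is in the spirit of Coron's return method [Co]. Tall, sparse oscillations are familiar from intermittent convex integration [BV]. Weighted ray transforms arising from products of Gaussian beams appear in [FO]. Section 6 uses orthogonality of scales, as in [BG].

## 2. A transversality formulation

In Sections 2–6 we assume GCC and use the time interval $I=(-T/2,T/2)$. Put $Q=I\times M$, $N(a)=|a|^{p-1}a$, $p'=p/(p-1)$, and

$$X=L^{\sigma p}_tL^{2p}_x,\qquad V=L^{\sigma p'}_tL^{2p'}_x.$$

Then $\|qv\|_Y\le\|q\|_V\|v\|_X$. Also $L^{2p}(Q)\subset X\subset L^2(Q)\subset Y$ and $Y^*\subset L^2(Q)$.

Bounded subsets of $\mathcal E$ are precompact in $C_tL^2$. For $d=3$ they are bounded in $L^5_tL^{10}_x$ by the Strichartz estimate [BLP, BSS], and hence in $L^8(Q)$. By Sobolev embedding and interpolation, $\mathcal E\subset X$ continuously, and compactly in the subcritical case.

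Let $Z\subset\mathcal E$ consist of the functions with zero Cauchy data at both ends of $I$. Linear controllability with $L^2$ controls ([BLR]; see [LLTT] for this formulation) provides:

* a function $u_L\in\mathcal E$ with $\Box u_L\in Y_\omega$, having the initial state of $u_-$ and the final state of $u_+$;
* a bounded linear map $K:Y\to Z$ with $\Box KG-G\in Y_\omega$ for every $G\in Y$.

The map $K$ is compact into $L^2(Q)$. In the subcritical case it is compact into $X$.

By (2), for every $\eta>0$,

$$|f'(a+b)-f'(a)|\le\eta(1+|a|)^{p-1}+C_\eta|b|^{p-1}. \tag{3}$$

To see this, separate the cases $|b|\le\theta(1+|a|)$ and $|b|>\theta(1+|a|)$, with $\theta$ small. It follows that $f:X\to Y$ is $C^1$, and that $f':X\to V$ is uniformly continuous on bounded sets.

Call a subset of $V$ *tame* if, for every $\eta>0$, it lies within distance $\eta$ of a bounded subset of $L^\infty(Q)$. Uniformly for $q$ in a tame set,

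$$\|qv\|_Y\le\eta\|v\|_X+C_\eta\|v\|_{L^2(Q)}. \tag{4}$$

Each singleton is tame. Hence $qK:Y\to Y$ is compact, $(Kq)^2$ is compact on $X$, and $\mathrm{Id}+Kq$ is Fredholm.

For a linear space $\mathcal G$ with $Y_\omega\subset\mathcal G\subset Y$, define

$$\mathcal W(\mathcal G)=\{w\in Z:\Box w\in\mathcal G\}=\mathcal W(Y_\omega)+K\mathcal G. \tag{5}$$

Define also $\Psi:X\to X$ by $\Psi(u)=u+Kf(u)-u_L$.

**Definition.** A linear subspace $\mathcal W\subset X$ is *sufficient* if there is $u\in X$ with

$$\Psi(u)\in\mathcal W,\qquad \Psi'(u)X+\mathcal W=X.$$

If $\Psi(u)\in\mathcal W(Y_\omega)$, then $u\in u_L+Z$ and $\Box u+f(u)\in Y_\omega$. **To prove Theorem 1, it is therefore enough to show that $\mathcal W(Y_\omega)$ is sufficient.**

A *regular zero* of a map is a zero at which the derivative is onto.

**Lemma 4.** *Let $\Psi_n:\mathcal X\to X$ be $C^1$ maps on a Banach space, with derivatives equicontinuous at $\xi_0$ and $\Psi_n(\xi_0)\to0$. Suppose that, for some bounded linear $R:X\to\mathcal X$, the operators $B_n=\Psi_n'(\xi_0)R-\mathrm{Id}$ are uniformly bounded and $\|B_n^2\|\to0$. Then, for large $n$, $\Psi_n$ has a regular zero $\xi_n$, and $\xi_n\to\xi_0$.*

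*Proof.* Put $F_n(v)=\Psi_n(\xi_0+Rv)$. For large $n$, the operator $F_n'(0)$ has the uniformly bounded inverse $(\mathrm{Id}-B_n)(\mathrm{Id}-B_n^2)^{-1}$. So $v\mapsto v-F_n'(0)^{-1}F_n(v)$ is a contraction of a fixed small ball, on which $F_n'$ is invertible. Its fixed point has norm $O(\|F_n(0)\|)$. ∎

**Lemma 5.** *If the closure of $\mathcal W$ in $X$ is sufficient, then some finite-dimensional subspace of $\mathcal W$ is sufficient.*

*Proof.* Let $u_0$ be as in the definition for $\overline{\mathcal W}$. Since $\Psi'(u_0)$ is Fredholm, there is a finite-dimensional $\mathcal F\subset\mathcal W$ with $\Psi'(u_0)X+\mathcal F=X$. Choose $w_n\in\mathcal W$ tending to $\Psi(u_0)$. Apply Lemma 4 at $(u_0,0)$, with $B_n=0$, to the maps $(u,w)\mapsto\Psi(u)-w-w_n$ on $X\times\mathcal F$. It shows that $\mathcal F+\mathbb Rw_n$ is sufficient for large $n$. ∎

**Lemma 6.** *Let $\tau:M\to I$ be smooth. Suppose that, for some $\eta>0$, the space $\mathcal G$ contains every element of $Y$ supported in $\{|t-\tau(x)|\le\eta\}$. Then $\mathcal W(\mathcal G)$ is sufficient.*

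*Proof.* Decrease $\eta$ so that this layer avoids the ends of $I$. Choose a smooth $\chi$ equal to $1$ before the layer and $0$ after it. The function $u=\chi u_-+(1-\chi)u_+$ lies in $u_L+Z$ and satisfies $\Box u+f(u)\in\mathcal G$. Thus $\Psi(u)\in\mathcal W(\mathcal G)$.

Put $q=f'(u)$. Given $v\in X$, solve $\Box v_\pm+qv_\pm=-qv$ in $\mathcal E$, with zero Cauchy data at $\pm T/2$. This is possible by contraction on successive short intervals, on which the $V$-norm of $q$ is small. Then $v_1=\chi v_-+(1-\chi)v_+$ lies in $Z$, and

$$\Psi'(u)(v+v_1)-v=v_1+K(qv_1+qv)\in\mathcal W(\mathcal G).\qquad∎$$

## 3. Self-interaction creates forces

**Definition.** A *beam family over $\mathcal G$* consists of a finite measure space $(P,d\rho)$, positive numbers $\nu_n\to0$, and real functions $w_{n,\rho}\in Z$ and $e_{n,\rho}$, jointly measurable in $(\rho,t,x)$. We require $\Box w_{n,\rho}-e_{n,\rho}\in\mathcal G$ and the following two conditions.

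**(B1)** Uniformly in all remaining variables, $b_{n,\rho}=|w_{n,\rho}|+|e_{n,\rho}|$ satisfies
$$b_{n,\rho}\le C,\qquad\int_Qb_{n,\rho}\le C\nu_n,\qquad\int_Pb_{n,\rho}(t,x)\,d\rho\le C\nu_n.$$

**(B2)** For each test function $\zeta$ in the interior of $Q$, $\ \sup_\rho|\int_Qe_{n,\rho}\zeta|=o(\nu_n)$.

We call $G$ the *force* of the family if

$$\nu_n^{-1}\int_PN(w_{n,\rho})\,d\rho\to G\quad\text{weak-* in }L^\infty(Q).$$

Let $\mathcal G^+$ be the closed span in $Y$ of $\mathcal G$ and all such forces.

**Proposition 7.** *If $\mathcal W(\mathcal G^+)$ is sufficient, then $\mathcal W(\mathcal G)$ is sufficient.*

We use Young measures [Ba]. A sequence $S_n$ bounded in every $L^j(Q)$, $j<\infty$, has a subsequence that *generates* a measurable family $\pi=(\pi_{t,x})$ of probability measures on $\mathbb R$. This means that

$$\Theta(\cdot,S_n)\rightharpoonup\langle\pi,\Theta\rangle:=\int\Theta(\cdot,a)\,d\pi(a)\quad\text{in }L^2(Q)$$

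for every Carathéodory function $\Theta$ bounded by a polynomial in $|a|$.

Fix a beam family over $\mathcal G$ with force $G$, and put $\vartheta=\min(1,p-1)$.

**Lemma 8.** *For each $\varepsilon\in(0,1]$ there are sequences $S_n\in Z$ and $E_n$, bounded in every $L^j(Q)$, $j<\infty$, such that*

$$\Box S_n-E_n\in\mathcal G,\qquad E_n\rightharpoonup0\text{ in }L^2(Q),\qquad\|S_n\|_{L^2}^2+\|E_n\|_{L^2}^2\le C\varepsilon.$$

*The sequence $S_n$ generates a Young measure $\pi=\pi^\varepsilon$ satisfying, almost everywhere,*

$$\langle\pi,|a|^j\rangle\le C_j\varepsilon\quad(j\ge1),\qquad|\langle\pi,N\rangle-\varepsilon G|\le C\varepsilon^{1+\vartheta}, \tag{6}$$

$$\langle\pi,e^{i\theta a}\rangle=1+\varepsilon\psi_\theta+O_\theta(\varepsilon^2)\quad(\theta\in\mathbb Q). \tag{7}$$

*The constants and the functions $\psi_\theta\in L^\infty(Q)$ do not depend on $\varepsilon$.*

*Proof.* Rescaling $d\rho$ and $\nu_n$ together, we may assume that $P$ is a probability space. Pass to a subsequence along which $\nu_n^{-1}\int_P(e^{i\theta w_{n,\rho}}-1)\,d\rho$ has a weak-* limit $\psi_\theta$ for every rational $\theta$.

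Take $J=\lfloor\varepsilon/\nu_n\rfloor$ independent samples from $P$, and write $w_i,e_i,b_i$ for the corresponding functions. Set $S=\sum w_i$, $E=\sum e_i$ and $S^i=S-w_i$.

*Expectations.* At each point, $\mathbb Eb_i^j\le C_j\nu_n$. Expanding the power gives

$$\mathbb E\Big(\sum b_i\Big)^j\le C_j\varepsilon,\qquad j=1,2,\dots \tag{8}$$

Next,

$$\Big|N(S)-\sum N(w_i)\Big|=\Big|\sum w_i\big(|w_i+S^i|^{p-1}-|w_i|^{p-1}\big)\Big|\le C\sum b_i\big(|S^i|+|S^i|^{p-1}\big).$$

By independence, (8) and Jensen's inequality,

$$\mathbb EN(S)=J\int_PN(w_{n,\rho})\,d\rho+O(\varepsilon^{1+\vartheta}).$$

Independence also gives

$$\mathbb Ee^{i\theta S}=1+J\int_P(e^{i\theta w_{n,\rho}}-1)\,d\rho+O_\theta(\varepsilon^2).$$

*Fluctuations.* Let $\Theta$ be one of the countably many functions $|a|^j$ ($j=1,2,\dots$), $N(a)$ and $e^{i\theta a}$. Let $\zeta\in C(\overline Q)$. The Efron–Stein inequality, Cauchy–Schwarz and (B1) give, for some $k$,

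$$\begin{aligned}\operatorname{Var}\int_Q\zeta\Theta(S)&\le\sum_i\mathbb E\Big|\int_Q\zeta\big(\Theta(S)-\Theta(S^i)\big)\Big|^2\\&\le C\nu_n\sum_i\int_Q\mathbb Eb_i\;\mathbb E(1+|S^i|)^k\le CJ\nu_n^2\to0.\end{aligned}$$

*Selection.* By (8) and Markov's inequality, with probability at least $1/2$ we have $\int_Q(\sum b_i)^j\le2^{j+1}C_j|Q|\varepsilon$ for all $j$. We can choose outcomes $(S_n,E_n)$ in these events so that $\int\zeta(\Theta(S_n)-\mathbb E\Theta(S))\to0$ for all the above $\Theta$ and a countable dense set of $\zeta$.

A subsequence generates a Young measure, which satisfies (6) and (7) by the computed expectations. Noninteger moments follow from integer ones. Finally, (B2) gives $E_n\to0$ in distributions, and hence weakly in $L^2$. ∎

**Lemma 9.** *For each $\varepsilon\in(0,1]$ there are a measurable family of probability measures $\mu^\varepsilon$ satisfying (6), and a sequence $S_n$ bounded in $L^{4p}(Q)$, such that $\operatorname{dist}_X(S_n,\mathcal W(\mathcal G))\to0$ and*

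$$K\big[\zeta\,(\Theta(S_n)-\langle\mu^\varepsilon,\Theta\rangle)\big]\to0\text{ in }X\qquad(\zeta\in L^\infty(Q),\ \Theta\in C_c(\mathbb R)). \tag{9}$$

In the subcritical case this follows at once from Lemma 8, because $S_n-KE_n\in\mathcal W(\mathcal G)$ and $K:Y\to X$ is compact. The critical case is proved in Section 6.

*Proof of Proposition 7.* Write $\mathcal W=\mathcal W(\mathcal G)$. By (5) and Lemma 5, there are forces $G_1,\dots,G_k$, numbers $\beta_i$ and $u_0\in X$ with

$$\Psi(u_0)+\sum_{i\le k}\beta_iKG_i\in\mathcal W,\qquad\Psi'(u_0)X+\mathcal W+\operatorname{span}(KG_i)_{i\le k}=X. \tag{10}$$

Listing a force twice if necessary, we may assume that every $\beta_i$ is nonzero. We show that $G=G_k$ can be removed from (10), with the other coefficients remaining nonzero. The proposition then follows by induction.

Given $H:X\times\mathbb R\to Y$ and a finite-dimensional $\mathcal F\subset\mathcal W$, define on $X\times\mathbb R\times\mathbb R^{k-1}\times\mathcal F$ the map

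$$\Psi_H(u,\lambda,\beta,w)=u+KH(u,\lambda)-u_L+\sum_{i<k}\beta_iKG_i-w.$$

Take $H^0(u,\lambda)=f(u)+\alpha N(\lambda)G$, and choose $\lambda_0$ with $\alpha N(\lambda_0)=\beta_k$. Then $N'(\lambda_0)\ne0$. By (10), for a suitable $\mathcal F$, the map $\Psi_{H^0}$ has a regular zero $\xi_0=(u_0,\lambda_0,\beta_1,\dots,\beta_{k-1},w_0)$. Its derivative is Fredholm, so it has a bounded right inverse.

*Step 1: tall, sparse oscillations act as a force.* Let $\tilde\mu^\varepsilon$ be the image of $\mu^\varepsilon$ under $a\mapsto\varepsilon^{-1/p}a$. By (6),

$$\langle\tilde\mu^\varepsilon,|a|\rangle\le C\varepsilon^{1-1/p},\qquad\langle\tilde\mu^\varepsilon,|a|^p\rangle\le C,\qquad\langle\tilde\mu^\varepsilon,N\rangle=G+O(\varepsilon^\vartheta).$$

Set $H^\varepsilon(u,\lambda)=\int f(u+\lambda a)\,d\tilde\mu^\varepsilon(a)$. Apply (3) and Hölder's inequality, first in $a$ and then in $(t,x)$. This shows that the maps $H^\varepsilon$ are $C^1$, with derivatives equicontinuous on bounded sets.

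Let $\varepsilon\to0$ along a sequence. At almost every point, $\langle\tilde\mu^\varepsilon,\Theta\rangle\to\Theta(0)$ for every continuous $\Theta$ that is $o(|a|^p)$ at infinity. By (2), this applies to

$$f(u_0+\lambda_0a)-\alpha N(\lambda_0)N(a),\qquad f'(u_0+\lambda_0a),\qquad af'(u_0+\lambda_0a)-\alpha N'(\lambda_0)N(a).$$

By dominated convergence in $Y$, $V$ and $Y$ respectively, the value and derivative of $H^\varepsilon$ at $(u_0,\lambda_0)$ converge in norm to those of $H^0$.

By Lemma 4, we can fix $\varepsilon$ so that $\Psi_{H^\varepsilon}$ has a regular zero $\xi_1=(u_1,\lambda_1,\dots)$ with all $\beta_i\neq0$.

*Step 2: realizing the oscillations.* Take $S_n$ from Lemma 9, and choose $W_n\in\mathcal W$ with $W_n-\varepsilon^{-1/p}S_n\to0$ in $X$. The maps $H_n(u,\lambda)=f(u+\lambda W_n)$ have equicontinuous derivatives on bounded sets.

Let $r_n\in Y$, $q_n\in V$ and $h_n\in Y$ be the value, the $u$-derivative and the $\lambda$-derivative of $H_n-H^\varepsilon$ at $(u_1,\lambda_1)$. We claim that $\{q_n\}$ is tame and that

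$$Kr_n\to0,\qquad Kh_n\to0,\qquad K(q_nv)\to0\quad\text{for each }v\in X. \tag{11}$$

By uniform continuity, we may replace $W_n$ by $\varepsilon^{-1/p}S_n$ and assume that $u_1$ and $v$ are simple functions. Then $q_n$ is bounded in $L^{4p'}(Q)$, so it is tame by truncation. Each of $r_n$, $h_n$ and $q_nv$ is a finite sum of terms $\zeta(\Theta(S_n)-\langle\mu^\varepsilon,\Theta\rangle)$, with $\Theta$ continuous and $O(1+|a|^p)$. By the $L^{4p}$ bound and (6), truncating $\Theta$ causes a uniformly small error in $L^2(Q)$. So (11) follows from (9).

Let $R$ be a bounded right inverse of $\Psi'_{H^\varepsilon}(\xi_1)$, with $u$-component $R_1$ and $\lambda$-component $R_2$. The operators in Lemma 4 are

$$B_nv=K(q_nR_1v)+(R_2v)Kh_n.$$

The right-inverse identity has the form $R_1=\mathrm{Id}-KqR_1+(\text{finite rank})$, with $q\in V$. Hence $R_1K:Y\to L^2(Q)$ is compact. A finite-net argument using (4) and (11) gives $\|Kq_nR_1K\|_{Y\to X}\to0$. Therefore $\|B_n^2\|\to0$.

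By Lemma 4, $\Psi_{H_n}$ has a regular zero near $\xi_1$ for large $n$. But

$$\Psi_{H_n}(u,\lambda,\beta,w)=\Psi(u+\lambda W_n)-\lambda W_n+\sum_{i<k}\beta_iKG_i-w,$$

and $W_n\in\mathcal W$. So (10) holds at $u+\lambda W_n$ with $k-1$ forces. ∎

From now on, put $\mathcal G_0=Y_\omega$ and $\mathcal G_{j+1}=\mathcal G_j^+$. By Proposition 7, it is enough to show that some $\mathcal W(\mathcal G_j)$ is sufficient.

## 4. Proof of Theorem 1 for $d\ge2$

### Rays through the middle time slice

By GCC and compactness, there is $\delta>0$ such that every generalized geodesic $c$ meets $\omega$ at some parameter $|s|<\ell:=T/2-\delta$.

**Lemma 10.** *For almost every interior point $x_0\notin\omega$, there is a broken geodesic $c:[s_-,s_+]\to M$ such that:*

* *$-\ell<s_-<0<s_+<\ell$, $\ c(0)=x_0$, and $c(s_\pm)\in\omega\setminus\partial M$;*
* *$c$ has finitely many reflections, all transversal and none normal;*
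* *$c$ does not pass twice through the same point of phase space.*

*Proof.* Let $A_\pm$ be the set of interior unit vectors whose geodesic satisfies $c(\pm s)\in\omega$ for some $s\in(0,\ell)$. These sets are open, cover every unit sphere $S_xM$, and are exchanged by the antipodal map. Since $S_xM$ is connected, the open set $A_+\cap A_-$ meets every such sphere.

Almost every unit vector generates a geodesic with only finitely many reflections in $[-T,T]$, all transversal [CFS, Ch. 6]. Those with a normal reflection form a null set, since $d\ge2$. Fubini's theorem gives the first two properties.

The third property can fail only if $c$ is periodic, say with least period $L$. In that case let $O=\{s\in(0,L):c(s)\in\omega\}$, a nonempty open set. Choose $s_+\in O$ near $\inf O$ and $s_-+L\in O$ near $\sup O$. Then $s_+-s_-<L$. ∎

Fix such a geodesic. Take a small transversal to the geodesic flow at $(c(0),\dot c(0))$, with coordinates $z$ in a ball $B\subset\mathbb R^{2d-2}$ centred at $0$. Let $c_z$ be the corresponding broken geodesics on $[s_-,s_+]$.

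For small $B$, they keep their endpoints in $\omega$ and the last two properties of Lemma 10. No two subarcs of $c_z$ overlap: equal orientations would repeat a phase point, and opposite orientations would force a normal reflection halfway between them. Hence each $c_z$ has only finitely many multiple points.

The reflection times are smooth in $z$. A function of $(s,z)$ is called *piecewise smooth* if it is smooth up to the boundary on each region between consecutive reflection times. On each region, $(s,z)\mapsto(c_z(s),\dot c_z(s))$ is a local diffeomorphism into the unit sphere bundle, so $(s,z)\mapsto c_z(s)$ is a submersion. The coarea formula gives:

**(P)** The push-forward of $ds\,dz$ under $(s,z)\mapsto c_z(s)$ has bounded density. If $z$ is restricted to a ball of radius $r$, the density is $O(r^{d-1})$.

For a bounded function $A(t,s,z)$, define its back-projection $\mathsf B[A]\in L^\infty(Q)$ by

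$$\int_Q\mathsf B[A]\,\zeta=\iiint A(t,s,z)\,\zeta(t,c_z(s))\,dt\,ds\,dz.$$

By (P), this identity holds for all $\zeta\in L^1(Q)$.

### First generation: forces along rays

**Lemma 11.** *There is a real piecewise smooth function $m(s,z)$, with $m(0,0)\ne0$, such that*

$$\mathsf B[m(s,z)F(t\pm s)\phi(z)]\in\mathcal G_1\qquad\text{for all }F\in C_c^\infty(-\delta,\delta),\ \phi\in C_c^\infty(B).$$

*Proof.* We use Gaussian beams with transversal reflections [Ra, KKL]. Carry out their construction to high order, and subtract an extension of the small boundary error. This gives smooth functions $U_{h,z}(s,x)$, vanishing on $\partial M$, with the following properties.

Uniformly in $z$,

$$|\Box U_{h,z}|\le Ch^d,\qquad|U_{h,z}|+h|\partial_sU_{h,z}|\le Ce^{-\operatorname{dist}(x,c_z(s))^2/(Ch)}+Ch^{d+1}.$$

If $s$ is not a reflection time, then in normal coordinates at $c_z(s)$, locally uniformly in $y$,

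$$U_{h,z}(s,\sqrt h\,y)=a\exp\Big(\frac{i}{\sqrt h}\,\dot c_z(s)\cdot y+\frac i2\,\mathsf Hy\cdot y\Big)+o(1).$$

Here $a(s,z)\ne0$, $a(0,z)=1$ and $\operatorname{Im}\mathsf H(s,z)>0$. Both $a$ and $\mathsf H$ are piecewise smooth, since they solve the transport and Riccati equations along the rays with smooth reflection rules.

Choose $0\le\chi\in C_c^\infty(s_-,s_+)$ such that $\chi(0)=1$, $\chi^p$ is smooth, and $c_z(s)\in\omega$ for $s\in\operatorname{supp}\chi'$ and $z\in\overline B$. By linearity we may assume that $F$ and $\phi$ are nonnegative. For $\kappa\in\mathbb R$, put

$$w_{h,(\tau,z)}(t,x)=\chi(t-\tau)\operatorname{Re}\big(U_{h,z}+\kappa U_{h/2,z}\big)(t-\tau,x),$$

with measure $F(\tau)\phi(z)\,d\tau\,dz$ and $\nu=h^{d/2}$. These functions lie in $Z$, and $e:=1_{M\setminus\omega}\Box w=O(h^d)$. The Gaussian bound and (P) give (B1), and (B2) is immediate. So this is a beam family over $Y_\omega$.

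Put $q(y)=\frac12\operatorname{Im}\mathsf Hy\cdot y$. Rescaling and averaging over the fast phase shows that the force is $\mathsf B[m_\kappa F(t-s)\phi]$, where

$$m_\kappa(s,z)=\frac{\chi^p}{2\pi}\int_{\mathbb R^d}\int_0^{2\pi}N\Big(\operatorname{Re}\big[ae^{i\theta-q}+\kappa ae^{2i\theta-2q}\big]\Big)\,d\theta\,dy.$$

Since $\mathcal G_1$ is a closed linear space, we may replace $m_\kappa$ by its derivative at $\kappa=0$:

$$m=p\,C_p\,\chi^p|a|^{p-1}(\operatorname{Re}a)\int_{\mathbb R^d}e^{-(p+1)q}\,dy,\qquad C_p=\frac1{2\pi}\int_0^{2\pi}|\cos\theta|^{p-1}\cos2\theta\,d\theta.$$

We have $C_p>0$, because both factors increase with $\cos^2\theta$ and $\cos2\theta$ has mean zero. Thus $m$ is piecewise smooth and $m(0,0)>0$. The symmetry $t\mapsto-t$, which preserves $\mathcal G_1$, gives the other sign. ∎

### Second generation: localized forces

Both families of forces in Lemma 11 live on the surfaces $\mathbb R\times c_z$. We now make them interact.

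**Lemma 12.** *There is a bounded, piecewise continuous function $k(s,z)$, with $k(0,0)\neq0$, such that*

$$\mathsf B\big[k(s,z)\,N\big(F_+(t-s)+F_-(t+s)\big)\,\phi(z)\big]\in\mathcal G_2$$

*for all $F_\pm\in C_c^\infty(-\delta,\delta)$ and $\phi\in C_c^\infty(B)$.*

*Proof.* We may assume $\phi\ge0$. Write $F=F_+(t-s)+F_-(t+s)$.

Let $A_{s,z}:\mathbb R^{2d-2}\to\dot c_z(s)^\perp$ be the normal component of $\partial_zc_z(s)$. It is onto. Choose linear coordinates $z=(z',z'')\in\mathbb R^{d-1}\times\mathbb R^{d-1}$ in which $A_{0,0}z=z'$, relative to an orthonormal basis of the target.

Choose $W_0,\psi_0\in C_c^\infty(\mathbb R^{d-1})$ with $\int W_0=0$, $\int N(W_0)\ne0$ and $\int\psi_0=1$. This is possible since $p>1$. Put

$$\Phi(z)=-\Delta W_0(z')\,\psi_0(z''),\qquad\Phi_{r,\rho}(z)=r^{2-2d}\,\Phi\big((z-\rho)/r\big).$$

All moments of $\Phi$ of order at most two vanish. Also, $\Phi$ is the divergence of a compactly supported smooth field.

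Let $\Lambda=(1-\Delta)^{-1}$, with Dirichlet conditions. For $\rho\in\operatorname{supp}\phi$ and small $r$, define

$$G_{r,\rho}=r^{d-3}\,\mathsf B[mF\Phi_{r,\rho}],\qquad w_{r,\rho}=\Lambda G_{r,\rho},\qquad e_{r,\rho}=(\partial_t^2-1)w_{r,\rho}.$$

Then $w_{r,\rho}\in Z$ and $\Box w_{r,\rho}-e_{r,\rho}=G_{r,\rho}\in\mathcal G_1$. We show that this is a beam family, with measure $\phi(\rho)\,d\rho$ and $\nu=r^{d-1}$.

*Condition (B1).* We claim that

$$|w_{r,\rho}|+|\partial_t^2w_{r,\rho}|\le\frac Cr\int_{s_-}^{s_+}\Big(1+\frac{\operatorname{dist}(x,c_\rho(s))}r\Big)^{-d-1}ds\le C\Big(1+\frac{\operatorname{dist}(x,c_\rho)}r\Big)^{-d}. \tag{12}$$

The second inequality holds because $c_\rho$ spends time $O(R)$ in any ball of radius $R$. For the first, we use the standard Green function bounds, valid up to the boundary:

$$|\Lambda(x,y)|\le C\operatorname{dist}(x,y)^{1-d},\qquad|\nabla_y^j\Lambda(x,y)|\le C\operatorname{dist}(x,y)^{2-d-j}\quad(1\le j\le3).$$

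Reparametrize each smooth piece of $c_z$ affinely as $\tilde c(\varsigma,z)$, with $\varsigma\in[0,1]$. Then $w_{r,\rho}$ and $\partial_t^2w_{r,\rho}$ are finite sums of terms

$$r^{d-3}\int_0^1\!\int\Lambda(x,\tilde c(\varsigma,z))\,b(t,\varsigma,z)\,\Phi_{r,\rho}(z)\,dz\,d\varsigma,$$

with $b$ smooth. Put $D(\varsigma)=\operatorname{dist}(x,\tilde c(\varsigma,\rho))$, and fix a large constant $C_0$.

Where $D>C_0r$, Taylor's formula in $z$ and the vanishing moments bound the inner integral by $Cr^3D^{-d-1}$. This agrees with (12).

Where $D\le C_0r$, integrate by parts once in $z$ and use (P). The total contribution is at most

$$Cr^{d-3}\cdot r^{3-2d}\cdot r^{d-1}\int_{\operatorname{dist}(x,y)\le Cr}\operatorname{dist}(x,y)^{1-d}\,dy\le C.$$

If this second region is nonempty, the middle term of (12) is bounded below. This proves (12). Together with (P), it gives (B1).

*Condition (B2).* For a test function $\zeta$, the function $\Lambda(\partial_t^2-1)\zeta$ is smooth up to the boundary. So $\int e_{r,\rho}\zeta$ equals $r^{d-3}$ times the integral of $\Phi_{r,\rho}$ against a fixed smooth function of $z$. It is therefore $O(r^d)=o(\nu)$.

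*The force.* Let $\Gamma_{s,\rho}$ be the push-forward of $\Phi$ under $A_{s,\rho}$. It is smooth and compactly supported on $\dot c_\rho(s)^\perp$, and its moments of order at most two vanish. Its Newtonian potential $W_{s,\rho}$ therefore satisfies

$$-\Delta W_{s,\rho}=\Gamma_{s,\rho},\qquad|W_{s,\rho}(y)|\le C(1+|y|)^{-d}.$$

It depends piecewise continuously on $(s,\rho)$, and $W_{0,0}=W_0$.

Fix $t,\rho,s$ such that $c_\rho(s)$ is not an endpoint, a reflection point or a multiple point. Put $v_r(y)=w_{r,\rho}(t,\exp_{c_\rho(s)}(ry))$. By (P), $r^2G_{r,\rho}$ is bounded. In the definition of $\mathsf B$, substitute $s+r\varsigma$ for $s$ and $\rho+r\eta$ for $z$. This shows that, in the variable $y$,

$$r^2G_{r,\rho}\to m(s,\rho)F(t,s)\,\Gamma_{s,\rho}(y_\perp)\quad\text{in distributions}.$$

By interior elliptic estimates, $v_r$ is precompact for locally uniform convergence. By (12), every limit $v$ is bounded and tends to zero as $|y_\perp|\to\infty$. It solves $-\Delta v=mF\,\Gamma_{s,\rho}(y_\perp)$. Liouville's theorem gives $v=mF\,W_{s,\rho}(y_\perp)$.

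By (12), balls of radius $\eta$ around the finitely many excluded points contribute $O(\eta)$ to $r^{1-d}\int_M|w_{r,\rho}|^p$ in the limit. Elsewhere we use Fermi coordinates and dominated convergence. For continuous $\zeta$, we obtain

$$r^{1-d}\int_MN(w_{r,\rho})\,\zeta\,dx\to\int k(s,\rho)\,N(F(t,s))\,\zeta(t,c_\rho(s))\,ds,$$

where

$$k(s,\rho)=N(m(s,\rho))\int N(W_{s,\rho})\,dy.$$

Integrating in $t$ and $\rho$ identifies the force. Finally, $k(0,0)\neq0$ by the choice of $W_0$. ∎

### Conclusion

Let $\varphi\in Y^*\subset L^2(Q)$ annihilate $\mathcal G_2$. By Lemma 12, the function $k(s,z)\varphi(t,c_z(s))$ is orthogonal to

$$\Big[N\big(F_+(t-s)+F_-(t+s)\big)-N\big(F_+(t-s)\big)-N\big(F_-(t+s)\big)\Big]\phi(z).$$

Take $F_\pm$ to be translates and dilates of one nonnegative bump. The bracket is nonnegative, and it is positive exactly where both bumps are positive. After normalization, it is an approximate identity at any chosen point of $\{|t-s|<\delta,\ |t+s|<\delta\}$.

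Hence $k(s,z)\varphi(t,c_z(s))=0$ almost everywhere on that region times $B$. Since $k\ne0$ near $(0,0)$ and $(s,z)\mapsto c_z(s)$ is a submersion, $\varphi$ vanishes for $|t|\le\delta/2$ and $x$ near $x_0$. It also vanishes for $x\in\omega$. By Lemma 10, these neighbourhoods and $\omega$ cover an open set of full measure.

By the Hahn–Banach theorem, $\mathcal G_2$ contains every element of $Y$ supported in $\{|t|\le\delta/2\}$. Lemma 6 and two applications of Proposition 7 prove Theorem 1 for $d\ge2$. ∎

## 5. Proof of Theorem 1 for $d=1$

Here $M$ is a circle or an interval $[0,L]$. Let $\Pi:\mathbb R\to M$ be the covering map or the $2L$-periodic folding map. For compactly supported $v$, put

$$\mathcal Rv(t,x)=\sum_{\Pi(y)=x}\Pi'(y)\,v(t,y),\qquad x\notin\partial M.$$

This is the method of images. The operator $\mathcal R$ commutes with $\Box$, and maps smooth functions to smooth functions satisfying the boundary condition.

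Let $\ell_\pm(x)=\inf\{s>0:\Pi(x\pm s)\in\omega\}$. These functions are upper semicontinuous, and GCC gives $\ell_++\ell_-<T$. So

$$\mathcal U=\{(t,x):\ \ell_-(x)-T/2<t<T/2-\ell_+(x)\}$$

is open, and its fibres over $M$ are nonempty intervals. By a partition of unity, it contains the graph of a smooth function $\tau:M\to I$.

Fix $(t_0,x_0)\in\mathcal U$. The line $y=x_0+t-t_0$ passes over $\omega$ at times in $I$ both before and after $t_0$. So there are an open interval $J\ni x_0-t_0$ and a function $0\le\chi\in C_c^\infty(I)$, equal to $1$ near $t_0$, such that $\Pi(t+J)\subset\omega$ whenever $\chi(t)\notin\{0,1\}$.

We claim that, for every $j\ge0$,

$$\mathcal R\big[\chi(t)\,t^jF(y-t)\big]\in\mathcal G_{j+1}\qquad(F\in C_c^\infty(J)). \tag{13}$$

Assume this for all smaller $j$. We may take $F\ge0$. Let $a(t)=1+\kappa t^j$, and let $\psi\ge0$ be a bump with $\int\psi^p=1$. Put

$$w_{r,\rho}=\mathcal R\Big[\chi(t)\,a(t)\,\psi\Big(\frac{y-t-\rho}r\Big)\Big].$$

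Each term of $\Box w_{r,\rho}$ contains a derivative of $\chi$ or of $a$. Terms of the first kind lie in $Y_\omega$. The others lie in $\mathcal G_j$ by the induction hypothesis. So this is a beam family over $\mathcal G_j$, with $e=0$, $\nu=r$ and measure $F(\rho)\,d\rho$.

Incident and reflected pulses overlap on a set of measure $O(r^2)$. Since $N$ is odd, the force is $\mathcal R[N(\chi a)F(y-t)]$. Modulo $Y_\omega$, this equals $\mathcal R[\chi N(a)F(y-t)]$. Differentiating at $\kappa=0$ proves (13).

By the Weierstrass theorem, $\mathcal G_\infty=\overline{\bigcup_j\mathcal G_j}$ contains every element of $Y$ supported near $(t_0,x_0)$. By compactness and Lemma 6, $\mathcal W(\mathcal G_\infty)$ is sufficient. By (5) and Lemma 5, some $\mathcal W(\mathcal G_j)$ is sufficient. Proposition 7 finishes the proof. ∎

## 6. Proof of Lemma 9 in the critical case

Now $X=L^5_tL^{10}_x$, and $K:Y\to X$ is not compact. We compensate by using many widely separated scales.

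If $v\in X$, and $v_n$ is bounded in $X$ and tends to zero in measure, then

$$\limsup\|v+v_n\|_X^5\le\|v\|_X^5+\limsup\|v_n\|_X^5. \tag{14}$$

Indeed, choose $\eta_n\to0$ so that $A_n=\{|v_n|>\eta_n\}$ has measure tending to zero. Then $v+v_n=v1_{A_n^c}+v_n1_{A_n}+o(1)$ in $X$. For functions with disjoint supports, $\|\cdot\|_X^5$ is subadditive.

*The limiting measure.* Fix $\varepsilon$. Let $\mu_k$ be the $k$-fold convolution of the measure $\pi^{\varepsilon/k}$ from Lemma 8. Expanding powers of a sum of independent variables gives, uniformly in $k$,

$$\langle\mu_k,|a|^j\rangle\le C_j\varepsilon,\qquad\langle\mu_k,a^5\rangle=\varepsilon G+O(\varepsilon^2).$$

By (7), $\langle\mu_k,e^{i\theta a}\rangle\to e^{\varepsilon\psi_\theta}$ almost everywhere, for all rational $\theta$. By tightness, $\mu_k$ converges weakly at almost every point to a probability measure $\mu^\varepsilon$. By the moment bounds, $\mu^\varepsilon$ satisfies (6).

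*The sequence.* Fix $k$, and take $S_n$, $E_n$ and $\pi$ from Lemma 8 with parameter $\varepsilon/k$. We choose indices $n_1,\dots,n_k$ successively, and put $\Sigma_j=S_{n_1}+\dots+S_{n_j}$. For a function $\Theta$, let

$$\Theta_j(t,x,a)=\int\Theta(a+b)\,d\pi_{t,x}^{*(k-j)}(b).$$

Then $\Theta(\Sigma_k)-\langle\mu_k,\Theta\rangle=\sum_{j\le k}D_j$, where

$$D_j=\Theta_j(\Sigma_{j-1}+S_{n_j})-\int\Theta_j(\Sigma_{j-1}+b)\,d\pi(b).$$

Suppose that $\Theta$ is Lipschitz or that $\Theta=a^{20}$. With the earlier indices fixed, the Young measure property gives $D_j\rightharpoonup0$ in $L^2$ as $n_j\to\infty$. For Lipschitz $\Theta$, we also have $\|D_j\|_{L^2}\le C_\Theta k^{-1/2}$.

For such $\Theta$ and bounded $\zeta$, the function $K(\zeta D_j)$ therefore tends to zero in $L^2$ and has $X$-norm $O(k^{-1/2})$. The same holds for $KE_{n_j}$.

Enumerate a countable family of pairs $(\zeta,\Theta)$, dense in $L^2(Q)\times C_0(\mathbb R)$, with $\zeta$ bounded and $\Theta$ Lipschitz. By (14), we can choose each $n_j$ so large that, for the first $k$ pairs,

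$$\Big\|K\sum_j\zeta D_j\Big\|_X^5\le C_{\zeta,\Theta}\,k^{-3/2},\qquad\Big\|K\sum_jE_{n_j}\Big\|_X^5\le Ck^{-3/2}.$$

We also require $|\int_QD_j|\le1/k$ for $\Theta=a^{20}$.

As $k\to\infty$, the resulting functions $\Sigma_k$ stay bounded in $L^{20}(Q)$. Their distance to $\mathcal W(\mathcal G)$ tends to zero, since $\Sigma_k-K\sum_jE_{n_j}\in\mathcal W(\mathcal G)$. Moreover, $\langle\mu_k,\Theta\rangle\to\langle\mu^\varepsilon,\Theta\rangle$ in $L^2(Q)$. So (9) holds for the chosen pairs, and for all pairs by density. ∎

## 7. Proof of Proposition 3

By continuity of the flow, we may perturb the geodesic so that it has only transversal reflections and still misses $\overline\omega$. Gaussian beams [Ra] then give solutions of $\Box\varphi_n=0$ with unit energy such that $\boldsymbol\varphi_n(0)\rightharpoonup0$ in $\mathcal H$ and $\|\partial_t\varphi_n\|_{L^\infty_tL^2(\omega)}\to0$. For a trajectory $u$, the energy pairing satisfies

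$$\langle\mathbf u(T),\boldsymbol\varphi_n(T)\rangle=\langle\mathbf u(0),\boldsymbol\varphi_n(0)\rangle+\int_0^T\!\!\int_M(g-f(u))\,\partial_t\varphi_n.$$

Fix the initial state, and consider the trajectories with $\|u\|_{\mathcal E}\le R$. For these, $g$ is bounded in $Y_\omega$ and $f(u)$ lies in a compact subset of $Y$. So the right side tends to zero uniformly. The closure of the corresponding set of final states therefore contains no ball. Taking the union over integers $R$ proves the proposition. ∎
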